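\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\begin{document}

\title[The Coincidence Set of an Elastic Plate]{Regularity of the Coincidence Set for an Elastic Plate Pressed onto a Rigid Ground}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free boundary of the fourth-order obstacle problem governing contact states of an electrostatically actuated plate is studied without any flatness or geometric assumption. Under a positive load and in any dimension, the gap grows at least cubically, the coincidence set has locally finite perimeter, and almost every free boundary point is regular or of zero density. In the plane, Caffarelli's alternative is established at every point, for positive $C^{1,1}$ loads and for the zero load: either the free boundary is a $C^{1+\alpha}$ curve near the point, or the coincidence set is asymptotically contained in a line.
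\end{abstract}
\maketitle

\section{Introduction}

In a microelectromechanical system (MEMS), an elastic plate clamped at height $H>0$ above a rigid ground plate $D\subset\R^2$ is pulled down by an electrostatic force $g$. A dielectric layer allows the two plates to touch. An equilibrium deflection $U\in H_0^2(D)$ then solves the variational inequality
\begin{equation}\label{vi}
\beta\Delta^2U-\big(\tau+a\|\nabla U\|_{L_2(D)}^2\big)\Delta U+\partial\mathbb{I}(U)\ni-g\quad\text{in }\ D\,,
\end{equation}
where $\beta>0$, $\tau,a\ge0$, and $\mathbb{I}$ is the indicator function of the constraint $U\ge-H$; see \cite{LW18}. For a beam, Lauren\c{c}ot and Walker \cite{LW22} construct energy minimizers, show that they satisfy \eqref{vi}, and compute $g$ from the electrostatic potential. The force is non-negative when the beam has a larger permittivity than the gap. Related models are treated in \cite{LW20,LNW22}. All these models are designed to admit a non-empty coincidence set $\{U=-H\}$. The aim of this paper is to describe the boundary of this set for a plate.

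The question is local, and $g$ enters it only as a load. We therefore take an open set $D\subset\R^n$, $n\ge2$, and $f\in L_{\infty,loc}(D)$. By a \emph{solution} we mean a function $u\in C(D)$ with $\Delta u\in L_{\infty,loc}(D)$ such that
\begin{equation}\label{op}
u\ge0\,,\qquad \mu:=\Delta^2u+f\ge0\,,\qquad \mu(\{u>0\})=0\,.
\end{equation}
Here $u$ is the gap $U+H$. Equivalently, $u+\varphi$ solves the biharmonic obstacle problem for an obstacle $\varphi$ with $\Delta^2\varphi=f$. Variational solutions to that problem have the required regularity when $\varphi\in C^2$, by the interior estimates of Frehse \cite{Fr71,Fr73} and of Caffarelli and Friedman \cite{CF79}. We set
\[
K:=\{u=0\}\,,\qquad \Omega:=\{u>0\}\,,\qquad \Gamma:=D\cap\partial K\,,
\]
and assume that one of the following holds:
\begin{equation}\label{load}
\operatorname*{ess\,inf}_{D'}f>0\ \text{ for all }\ D'\Subset D\,,\qquad\text{or}\qquad n=2\ \text{ and }\ f\equiv0\,.
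\end{equation}

For a membrane, Caffarelli's alternative \cite{Ca77} says that the free boundary is smooth near every point where the coincidence set has positive upper density. Much less is known for the plate; see the survey \cite{DH22}. When $n=2$, it is shown in \cite{CF79} that $u\in C^2$ and that $K$ lies on a $C^1$ curve near points where $\Delta u>0$. This does not cover the edge of a two-dimensional contact region, where $\Delta u=0$. For such points and $f\equiv0$, Aleksanyan \cite{Al19} proves that $\Gamma$ is $C^{1+\alpha}$, assuming that $u$ is already close to a one-dimensional solution and that $\Omega$ is a non-tangentially accessible domain. We know of no earlier result on this part of $\Gamma$ without assumptions of such a kind.

We call $x_0\in\Gamma$ \emph{regular} if
\[
u(x)=\big(p\cdot(x-x_0)\big)_+^3+o(|x-x_0|^3)\quad\text{for some }\ p\ne0
\]
and, near $x_0$ and after a rotation, $K$ is the subgraph of a function belonging to $C^{1+\alpha}$ for all $\alpha\in(0,1)$. The first result holds in every dimension.

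\begin{theorem}\label{T1}
Assume \eqref{load} and let $u$ be a solution to \eqref{op}.
\begin{itemize}
\item[(a)] Each point of $\Gamma$ has a neighborhood in which, for some $c>0$, one has $\sup_{B_r(x)}u\ge cr^3$ for all $x\in\bar\Omega$ and all small $r$.
\item[(b)] The set $K$ has locally finite perimeter, and $\Gamma$ has Lebesgue measure zero.
\item[(c)] The regular points form a relatively open subset of $\Gamma$, and $K$ has density zero at $\cH^{n-1}$-almost every other point of $\Gamma$.
\end{itemize}
\end{theorem}

In the physical dimension there is no exceptional set. This is our main result.

\begin{theorem}\label{T2}
Let $n=2$, assume \eqref{load}, and let $u$ be a solution to \eqref{op}. Suppose that $x_0\in\Gamma$ is not regular.
\begin{itemize}
\item[(a)] If $f$ is of class $C^{1,1}$ near $x_0$, then $K\cap B_r(x_0)$ is contained in a strip of width $o(r)$ as $r\to0$. In particular, $K$ has density zero at $x_0$.
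\item[(b)] In any case, $\liminf_{r\to0}r^{-2}|K\cap B_r(x_0)|=0$.
\end{itemize}
\end{theorem}

Both alternatives occur, and the exponent $3$ is optimal: near the origin, $(x_n)_+^3-(x_n)_+^4/24$ and $|x_n|^3-x_n^4/24$ solve \eqref{op} with $f\equiv1$. For the MEMS model we obtain the following.

\begin{corollary}\label{C1}
Let $U$ solve \eqref{vi} with a force $g$ that is locally bounded above and below by positive constants. Then $\{U=-H\}$ has locally finite perimeter in $D$, and each of its boundary points is regular or of lower density zero. If $\tau=a=0$ and $g\in C^{1,1}_{loc}(D)$, then each boundary point is regular or satisfies the conclusion of Theorem~\ref{T2}~(a). When $\tau=a=0$, this applies in particular to the small aspect ratio force $g=\lambda(U+H+W)^{-2}$ with constants $\lambda,W>0$.
\end{corollary}

The difficulty is that \eqref{op} has neither a comparison principle nor a known monotonicity formula. We use two second-order structures in their place.

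The first is that $\Delta(u^{2/3})$ is a supersolution of the operator $\mathrm{div}(u^{4/3}\nabla\cdot)$. The underlying identity is a pointwise relative of the integration by parts formulas used for the thin film equation in \cite{DGG98}. Together with a lower bound for $\Delta u$, which comes from the factorization of $\Delta^2$ in hyperbolic space, it yields $\Delta(u^{2/3})\ge c>0$ (Section~\ref{S2}). Flat free boundaries are then smooth by a linearization argument in the spirit of \cite{Al19} (Section~\ref{S3}).

The second is that, for $f\equiv0$, affine $\ell$, and $t\ge0$, both the positive and the negative part of $\ell(\Delta u+t)-2\nabla\ell\cdot\nabla u$ are subharmonic. In the plane, a four-phase version of the Alt--Caffarelli--Friedman formula \cite{ACF84,CTV05} then rules out critical zeros of these functions after blow-up. As in the Rad\'o--Kneser--Choquet theorem \cite{Du04}, this gives a sign to a Jacobian. That sign forces the blow-up of $\Omega$ to consist of null quadrature domains, which were classified by Sakai \cite{Sa81} (Section~\ref{S4}).

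\begin{remark}
We do not prove the alternative at every point when $n\ge3$. Nor do we study the existence of solutions to the three-dimensional transmission model of \cite{LW18}. For that model, boundedness and positivity of $g$ are hypotheses in Corollary~\ref{C1}.
\end{remark}

\section{Nondegeneracy of the Gap}\label{S2}

Throughout, $v:=\Delta u$ and $d:=\dist(\cdot,K)$. We first recall some facts that hold for any $f\in L_{\infty,loc}(D)$. For $p<\infty$ we have $u\in W^2_{p,loc}(D)\cap W^4_{p,loc}(\Omega)$. Hence $\nabla u=0$ on $K$ and $v=0$ a.e.\ on $K$.

Since $\Delta v=\mu-f$, the function $v$ is locally the sum of a bounded subharmonic function and a smooth one. So $v\in H^1_{loc}(D)$, and every point is a Lebesgue point of its upper semicontinuous representative, which we use from now on. The mean value of $u$ over $\partial B_r(x)$ is $u(x)+(v(x)+o(1))r^2/(2n)$. Therefore
\begin{equation}\label{vK}
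v\ge0\ \text{ on }\ K\,,\qquad\text{and $K$ has density zero wherever $v>0$}\,.
\end{equation}

If $n=2$, then $u\in C^2(D)$ by \cite{CF79}. The argument is local, and we recall it. The measure $\mu$ has no atoms, and the trace-free part of the Hessian of $|x|^2\log|x|$ is bounded. Hence $D^2u=\frac v2I+A$ with $A$ continuous and trace-free. At each point of $K$ the function $u$ has a second-order expansion with non-negative Hessian, and this Hessian is singular if the point is not isolated in $K$. Thus $v\ge2|A|$ on $K$ (operator norm), with equality at non-isolated points. So $v|_K$ is continuous, and the continuity principle for potentials \cite{La72} shows that $v$ is continuous.

In $\Omega$ we define
\[
\psi:=u^{1/3}\,,\qquad G:=\tfrac12\Delta(\psi^2)=\psi\Delta\psi+|\nabla\psi|^2\,,\qquad \cL:=\psi^{-4}\,\mathrm{div}(\psi^4\nabla\cdot)\,.
\]
A solution is \emph{admissible} if $0\le\operatorname{ess\,sup}f\le\kappa\operatorname{ess\,inf}f<\infty$ for a fixed $\kappa\geq 1$ and
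\[
G>0\,,\qquad|\nabla\psi|^2\le6G\qquad\text{in }\ \Omega\,.
\]
It is \emph{$c$-nondegenerate} if, in addition, $G\ge c>0$ in $\Omega$. Both properties are invariant under $u\mapsto u(r\cdot)/r^3$, which replaces $f$ by $rf(r\cdot)$. Multiplying $u$ by $A>0$ multiplies $G$ by $A^{2/3}$. Constants may depend on $n$ and $\kappa$ without mention. The purpose of this section is to prove:

\begin{theorem}\label{T3}
Assume \eqref{load} and let $u$ be a solution to \eqref{op}. Then each point of $\Gamma$ has a neighborhood in which $u$ is $c$-nondegenerate for some $c>0$.
\end{theorem}

We start with the basic identities.

\begin{lemma}\label{Lid}
In $\Omega$ one has $v=3\psi(G+|\nabla\psi|^2)$ and
\begin{equation}\label{LG}
\cL G+(\Delta\psi)^2+2|D^2\psi|^2=-\frac f{3\psi}\,,
\end{equation}
as well as
\begin{equation}\label{Lpsi}
\cL\psi^2=2G+8|\nabla\psi|^2\,,\quad \cL\log\psi=\frac{G+2|\nabla\psi|^2}{\psi^2}\,,\quad \cL\frac1\psi=-\frac{G+|\nabla\psi|^2}{\psi^3}\,.
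\end{equation}
\end{lemma}

\begin{proof}
The formula for $v$ and \eqref{Lpsi} follow from the chain rule. Next,
\[
\nabla\psi\cdot\nabla G=|\nabla\psi|^2\Delta\psi+\psi\nabla\psi\cdot\nabla\Delta\psi+2D^2\psi(\nabla\psi,\nabla\psi)\,,
\]
so that
\[
\Delta(\psi|\nabla\psi|^2)=2\nabla\psi\cdot\nabla G-|\nabla\psi|^2\Delta\psi+2\psi|D^2\psi|^2\,.
\]
Adding $\Delta(\psi G)=\psi\Delta G+2\nabla\psi\cdot\nabla G+G\Delta\psi$ and using $G-|\nabla\psi|^2=\psi\Delta\psi$, we find $\Delta v=3\psi\big(\cL G+(\Delta\psi)^2+2|D^2\psi|^2\big)$. Since $\Delta v=-f$ in $\Omega$, this is \eqref{LG}.
\end{proof}

To use \eqref{LG} we need a preliminary lower bound on $G$.

\begin{lemma}\label{LZ}
Let $x\in\Omega$, $\bar B_{2R}(x)\subset D$, and $f\ge0$ in $B_{2R}(x)$. Then, at $x$,
\begin{equation}\label{Z}
G\ge\frac15|\nabla\psi|^2-\frac{n^2}{R^2}\psi^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be any ball of radius $R$ containing $x$, and take its center as the origin. Set $w(y):=R^2-|y|^2$ and
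\[
Z:=w^2\Delta(u/w)=wv+4y\cdot\nabla u+\Big(2n+\frac{8|y|^2}{w}\Big)u\,.
\]
Then $Z=Y+8R^2u/w$ with $Y:=wv+4y\cdot\nabla u+(2n-8)u$, and a direct computation gives $\Delta Y=w\Delta v$. Hence, with $V:=8R^2/w^2$,
\[
(\Delta-V)Z=w(\mu-f)\le w\mu\quad\text{in }\ B\,.
\]
The function $\phi:=1/w+n/(4R^2)$ satisfies $(\Delta-V)\phi=-8/w^2$. Since $Z$ is bounded below, $\zeta:=(Z+\varepsilon\phi)_-$ is a bounded $H^1$-function with compact support in $B$ for each $\varepsilon>0$. It vanishes on $K$ by \eqref{vK}, and its mollifications converge to it at every point. Testing with them gives
\[
\int_B\big(|\nabla\zeta|^2+V\zeta^2\big)\,\rd y\le\int_Bw\zeta\,\rd\mu=0\,.
\]
Thus $Z(x)\ge0$.

As $B$ varies, $p:=2x/w(x)$ takes every value in $\R^n$, and $R^2/w(x)\le1+R|p|/2$. Dividing $Z(x)\ge0$ by $w(x)$, we get
\[
v+2p\cdot\nabla u+\Big(2|p|^2+\frac{n|p|}R+\frac{2n}{R^2}\Big)u\ge0\quad\text{at $x$, for all }\ p\in\R^n\,.
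\]
The choice $p=-\nabla u/(2u)$ and Young's inequality give
\[
v\ge\frac{|\nabla u|^2}{2u}-\frac{n|\nabla u|}{2R}-\frac{2nu}{R^2}\ge\frac{2|\nabla u|^2}{5u}-\frac{3n^2u}{R^2}\,.
\]
This is \eqref{Z}, because $|\nabla u|^2/u=9\psi|\nabla\psi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3} for a positive load]
Let $0\in\Gamma$, $\bar B_{3R}\subset D$, and $f\ge f_0>0$ in $B_{3R}$. Put $\Lambda:=n^2/R^2$, $\tilde G:=G+\Lambda\psi^2$, and $\bar\psi:=\max_{\bar B_R}\psi$. By \eqref{Z} and \eqref{Lpsi}, in $\Omega\cap\bar B_R$ we have
\[
|\nabla\psi|^2\le5\tilde G\,,\qquad\cL\psi^2\le42\tilde G\,,\qquad\cL\log\psi\ge-\Lambda\,.
\]
For $0<\delta\le\varepsilon$ consider
\[
\Phi:=\tilde G-\varepsilon\Big(1-\frac{|x|^2}{R^2}\Big)+\delta\log\frac{\bar\psi}\psi\,.
\]
The open set $\{\Phi<0\}\subset\Omega\cap B_R$ is relatively compact in $\Omega$, and $\Phi=0$ on its boundary. In this set $\tilde G<\varepsilon$, so \eqref{LG} gives
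\[
\psi\,\cL\Phi\le-\frac{f_0}3+\varepsilon\bar\psi\Big(43\Lambda+\frac{2n}{R^2}\Big)+\frac{8\varepsilon\sqrt{5\varepsilon}}R\,.
\]
Fix $\varepsilon$ so small that the right-hand side is negative. By the minimum principle the set is empty. Letting $\delta\to0$, we obtain $\tilde G\ge3\varepsilon/4$ in $\Omega\cap B_{R/2}$. Near the origin $\Lambda\psi^2\le\varepsilon/8$, whence $G\ge5\varepsilon/8$ and $|\nabla\psi|^2\le5\tilde G\le6G$.
\end{proof}

We record some consequences of the definitions. An admissible solution satisfies
\begin{equation}\label{cmp}
3\psi G\le v\le21\psi G\,,\qquad|\nabla u|^2\le3uv\qquad\text{in }\ \Omega\,.
\end{equation}
In particular $v\ge0$ everywhere. Since $u$ is subharmonic and $\Delta v\ge-f$,
\begin{equation}\label{int}
\sup_{B_r}\big(u+r^2v\big)\le Cr^{-n}\int_{B_{2r}}u\,\rd x+Cr^4\|f\|_\infty\,.
\end{equation}
Hence a sequence of admissible solutions that is bounded in $L_{1,loc}$, and whose loads tend to zero uniformly, has a subsequence converging in $C^1_{loc}$ to a solution with $f\equiv0$. The convergence is in $C^3_{loc}$ where the limit is positive, so $c$-nondegeneracy passes to the limit.

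If $u$ is $c$-nondegenerate and $x\in\Omega$, then $\psi^2(y)-c|y-x|^2/n$ is subharmonic in $\Omega$, positive at $x$, and negative on $K$. The maximum principle and continuity give
\begin{equation}\label{nd}
\sup_{B_r(x)}u\ge(c/n)^{3/2}r^3\,,\qquad x\in\bar\Omega\,,
\end{equation}
for all balls compactly contained in the domain.

The next two lemmas are planar. We set $s:=\psi^2/G$.

\begin{lemma}\label{LH}
Let $n=2$, $x\in\Omega$, and let $u$ be admissible near $\bar B_{d(x)}(x)$. Then $v(x)/C\le v\le Cv(x)$ in $B_{d(x)/2}(x)$ and, at $x$,
\begin{equation}\label{ud}
u\le Cvd^2\,,\qquad|\nabla u|\le Cvd\,,\qquad s\le Cd^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $d=d(x)$. In $B_d(x)$, $v$ is the sum of a non-negative harmonic function and the solution $\omega$ of $-\Delta\omega=f$ with zero boundary values. The latter lies between $(d^2-|y-x|^2)\inf f/4$ and $d^2\sup f/4$. Harnack's inequality gives the first claim, and also
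\[
v(y)\le\frac{Cv(x)\,d}{d-|y-x|}\,,\qquad y\in B_d(x)\,.
\]
We integrate $|\nabla\sqrt u|\le\sqrt v$ along a radius ending on $K$ and obtain $\sqrt{u(x)}\le C\sqrt{v(x)}\,d$. The other two bounds follow from \eqref{cmp}.
\end{proof}

\begin{lemma}\label{LE}
Let $n=2$, $x\in\Omega$, and let $u$ be admissible near $\bar B_r(x)$. Let
\[
W:=\lambda_1(G-m)+\lambda_2/\psi\,,\qquad\lambda_1\ge0\,,\quad\lambda_2>0\,,\quad m\le\inf_{\Omega\cap B_r(x)}G\,.
\]
Then there is $x'\in\Omega\cap\bar B_r(x)$ with $s(x')\ge(r/100)^2$ and $W(x')\le2W(x)$.
\end{lemma}

\begin{proof}
We may assume that $x$ lies in $E:=\{y\in\Omega\cap B_r(x):\sqrt{s(y)}<r/100\}$. By Lemma~\ref{Lid}, $\cL W\le0$ and
\[
\cL\log\sqrt s=\cL\log\psi-\tfrac12\cL\log G\ge1/s\,,
\]
so that $\cL\sqrt s\ge1/\sqrt s$. In $E$ we also have $\cL|y-x|^2\le4+8r\sqrt{6/s}\le20r/\sqrt s$. Therefore
\[
\Phi:=W+2W(x)\Big(\frac{|y-x|^2}{r^2}-\frac{20\sqrt s}r\Big)
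\]
satisfies $\cL\Phi\le0$ in $E$. It tends to $\infty$ at $K$, and $\Phi(x)\le W(x)$. So there is $x'\in\Omega\cap\partial E$ with $\Phi(x')\le W(x)$. If $|x'-x|=r$, then $\Phi(x')\ge8W(x)/5$, which is impossible. Hence $\sqrt{s(x')}=r/100$ and $W(x')\le7W(x)/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3} for $n=2$ and $f\equiv0$]
Let $0\in\Gamma$. By \eqref{Z} there is $\Lambda>0$ such that $G\ge|\nabla\psi|^2/5-\Lambda\psi^2$ in $\Omega$ near $0$. There the function $w:=v+6\Lambda u$ satisfies
\[
w\ge\frac{2|\nabla u|^2}{5u}+3\Lambda u\,,\qquad|v|\le w\,.
\]
Let $x\in\Omega$ be close to $0$ and $\rho<d=d(x)$. The mean of $w$ over $\partial B_\rho(x)$ equals $v(x)+6\Lambda(u(x)+\rho^2v(x)/4)\le Cw(x)$. Poisson's formula then gives $|v(y)|\le Cw(x)d/(d-|y-x|)$ in $B_d(x)$. We integrate
\[
|\nabla\sqrt u|\le\sqrt{|v|}+\sqrt{6\Lambda u}
\]
along a radius ending on $K$, and Gronwall's lemma yields $u(x)\le Cw(x)d^2$. Hence $v/u\to\infty$ as $x\to0$. Since $v\le3\psi(6G+5\Lambda\psi^2)$, also $G/\psi^2\to\infty$. So $u$ is admissible in some ball $B_{5r}$.

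Now apply Lemma~\ref{LE} with $W=G+\delta/\psi$ and let $\delta\to0$. By \eqref{ud}, for $x\in\Omega\cap B_r$ the value $2G(x)$ is at least the minimum of $G$ over $\bar B_{2r}\cap\{d\ge r/C\}$. This is a compact subset of $\Omega$, so the minimum is positive.
\end{proof}

\section{Improvement of Flatness}\label{S3}

We now show that closeness to a half-space solution implies regularity. Thanks to \eqref{nd}, no assumption on the geometry of $\Omega$ is needed.

\begin{proposition}\label{PF}
Given $c>0$ and $\alpha\in(0,1)$, there is $\varepsilon_*>0$ with the following property. Let $u$ be $c$-nondegenerate in $B_1$ and
\[
\|f\|_\infty+\|u-(x_n)_+^3\|_{L_\infty(B_1)}\le\varepsilon_*\,.
\]
Then, for each $x_0\in\Gamma\cap B_{1/2}$, there is $p(x_0)\in\R^n$ with $|p(x_0)-e_n|\le1/2$ and
\begin{equation}\label{exp}
\big\|u-\big(p(x_0)\cdot(x-x_0)\big)_+^3\big\|_{L_2(B_r(x_0))}\le r^{3+\alpha+n/2}\,,\qquad0<r\le1/2\,.
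\end{equation}
Moreover, all points of $\Gamma\cap B_{1/16}$ are regular.
\end{proposition}

The proof iterates the following lemma.

\begin{lemma}\label{LF}
Given $c>0$ and $\alpha\in(0,1)$, there are $\varepsilon_0,\vartheta\in(0,1/4)$ and $C_0$ with the following property. Let $u$ be $c$-nondegenerate in $B_1$ with $0\in\Gamma$. Let $\ell$ be affine with $1/2\le|\nabla\ell|\le2$ and $|\ell(0)|\le1$, and suppose that
\[
\|u-\ell_+^3\|_{L_2(B_1)}\le\varepsilon\le\varepsilon_0\,,\qquad\|f\|_\infty\le\varepsilon_0\varepsilon\,.
\]
Then there is an affine function $\hat\ell$ with $\|\hat\ell-\ell\|_{L_\infty(B_1)}\le C_0\varepsilon$, $|\hat\ell(0)|\le\vartheta$, and
\[
\|u-\hat\ell_+^3\|_{L_2(B_\vartheta)}\le\vartheta^{3+\alpha+n/2}\varepsilon\,.
\]
\end{lemma}

\begin{proof}
Consider $u_k$, $\ell_k$, $\varepsilon_k$ as in the statement with $\varepsilon_k\to0$ and $\|f_k\|_\infty/\varepsilon_k\to0$. It suffices to find $C_0$ and $\vartheta$, independent of the sequence, for which the conclusion holds along a subsequence.

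We may assume that $\ell_k\to\ell$. By \eqref{int}, $u_k\to\ell_+^3$ locally uniformly. Then $u_k(0)=0$ and \eqref{nd} imply $\ell(0)=0$, say $\ell=bx_n$ with $b\in[1/2,2]$. For large $k$, $u_k$ is positive on any given compact subset of $B_1\cap\{x_n>0\}$. By \eqref{nd}, it vanishes on any given compact subset of $B_1\cap\{x_n<0\}$.

Put $h_k:=(\ell_k)_+^3$ and $w_k:=(u_k-h_k)/\varepsilon_k$. The measure $\nu_k:=\Delta^2h_k$ is non-negative and supported in $\{\ell_k=0\}$. Hence
\[
\varepsilon_kw_k(\mu_k-\nu_k)=-h_k\mu_k-u_k\nu_k\le0\,.
\]
We test $\varepsilon_k\Delta^2w_k=\mu_k-\nu_k-f_k$ with $\eta^4w_k$, where $\eta$ is a cut-off function, and obtain
\[
\int\Delta w_k\,\Delta(\eta^4w_k)\,\rd x\le\frac{\|f_k\|_\infty}{\varepsilon_k}\int|w_k|\,\rd x\,.
\]
Since $\|w_k\|_{L_2(B_1)}\le1$, Young's inequality and interpolation give $\|w_k\|_{H^2(B_{3/4})}\le C$.

A subsequence converges weakly in $H^2(B_{3/4})$ and strongly in $L_2(B_{3/4})$ to some $w$. This function vanishes in $\{x_n<0\}$ and is biharmonic in $\{x_n>0\}$, so it satisfies clamped conditions on $\{x_n=0\}$. By boundary regularity,
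\[
|w(x)-(x_n)_+^2\lambda(x)|\le C|x|^4\quad\text{in }\ B_{1/2}
\]
for an affine $\lambda$ with $\|\lambda\|_{L_\infty(B_1)}\le C$. Set $\hat\ell_k:=\ell_k+\varepsilon_k\lambda/(3b^2)$. Then $\hat\ell_k(0)\to0$, and $((\hat\ell_k)_+^3-h_k)/\varepsilon_k\to(x_n)_+^2\lambda$ uniformly. Therefore
\[
\limsup_{k\to\infty}\varepsilon_k^{-1}\|u_k-(\hat\ell_k)_+^3\|_{L_2(B_\vartheta)}\le C\vartheta^{4+n/2}\,,
\]
and it remains to choose $\vartheta$ with $C\vartheta^{1-\alpha}<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PF}]
Let $x_0\in\Gamma\cap B_{1/2}$, $r_j:=\vartheta^j/2$, and $\varepsilon:=C\varepsilon_*/\varepsilon_0$. For small $\varepsilon_*$ we apply Lemma~\ref{LF} successively to $u(x_0+r_j\cdot)/r_j^3$. This produces affine functions $\ell^j$, with $\ell^0=x_n$, such that $|\ell^j(x_0)|\le r_j$ and
\begin{align*}
\|u-(\ell^j)_+^3\|_{L_2(B_{r_j}(x_0))}&\le\varepsilon\vartheta^{j\alpha}r_j^{3+n/2}\,,\\
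\|\ell^{j+1}-\ell^j\|_{L_\infty(B_{r_j}(x_0))}&\le C_0\varepsilon\vartheta^{j\alpha}r_j\,.
\end{align*}
Thus $\ell^j\to p(x_0)\cdot(x-x_0)$ with $|p(x_0)-e_n|\le C\varepsilon$, and \eqref{exp} holds with an additional factor $C\varepsilon$ on the right. By \eqref{int}, the expansion at $x_0$ also holds in the uniform norm with error $o(r^3)$.

Let $x_0,x_1\in\Gamma\cap B_{1/8}$ and $r:=|x_0-x_1|$. We compare the two expansions on a ball in $B_r(x_0)$, of radius comparable to $r$, on which $p(x_0)\cdot(x-x_0)\ge r/4$. This gives
\[
|p(x_0)-p(x_1)|\le C\varepsilon r^\alpha\,,\qquad|p(x_0)\cdot(x_1-x_0)|\le C\varepsilon r^{1+\alpha}\,.
\]
For small $\varepsilon_*$ we have $u>0$ in $B_{1/2}\cap\{x_n>1/100\}$ and, by \eqref{nd}, $u=0$ in $B_{1/2}\cap\{x_n<-1/100\}$. So every vertical segment of the cylinder $\{|x'|<1/16,\,|x_n|<1/16\}$ meets $\Gamma$, and it does so exactly once. In this cylinder $K$ is therefore a $C^{1+\alpha}$ subgraph. Since $u$ has a half-space expansion at each point of the graph, we may rescale there and repeat the argument with any other exponent $\alpha$.
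\end{proof}

A diagonal argument gives the form in which Proposition~\ref{PF} will mostly be used.

\begin{corollary}\label{CF}
Let $0\in\Gamma$, $r_k\to0$, and $\inf A_k>0$. Assume that the functions $u(r_k\cdot)/(A_kr_k^3)$ are $c$-nondegenerate in a fixed ball centered at $0$, with $c$ independent of $k$, and that they converge uniformly there to $u_0$. If $u_0(\rho_j\cdot)/\rho_j^3\to(p\cdot x)_+^3$ uniformly in $B_1$ for some $\rho_j\to0$ and $p\ne0$, then $0$ and all nearby points of $\Gamma$ are regular.
\end{corollary}

\section{Blow-Up Analysis in the Plane}\label{S4}

In this section $n=2$. Near a point of $\Gamma$, the size of $u$ may be very different in different parts of $\Omega$. We therefore blow up the set $K$ first, and then normalize $u$ separately in each component of the complement.

A \emph{rescaling sequence} is a sequence of $c$-nondegenerate solutions $u_k$ in $B_{R_k}$, with fixed $c$, such that
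\[
R_k\to\infty\,,\qquad\|f_k\|_\infty\to0\,,\qquad u_k(0)=0\,,\qquad\dist(0,\Omega_k)\to0\,.
\]
After extraction, $d_k\to d_\infty=\dist(\cdot,K_\infty)$ locally uniformly, where $K_\infty$ is closed and contains $0$. The components of $\R^2\setminus K_\infty$ are called \emph{cells}. In each cell $O$ we pick a point $x_O$ and put $a_k(O):=v_k(x_O)$. By \eqref{cmp}, \eqref{nd}, and Lemma~\ref{LH}, this sequence is bounded away from zero. After a further extraction it converges in $(0,\infty]$. We call $O$ \emph{weak} if the limit is finite and \emph{strong} otherwise.

By Lemma~\ref{LH} we may also assume that $u_k/a_k(O)\to u_O$ in $C^3_{loc}(O)$. The function $u_O\ge0$ is biharmonic in $O$, and
\begin{equation}\label{uO}
v_O:=\Delta u_O>0\,,\qquad u_O\le Cv_Od_\infty^2\,,\qquad|\nabla u_O|\le Cv_Od_\infty\,.
\end{equation}
These extractions are always understood.

\begin{lemma}\label{Lcell}
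Every rescaling sequence has the following properties.
\begin{itemize}
\item[(a)] The origin belongs to $\partial K_\infty$, and no cell is contained in a strip.
\item[(b)] If all cells meeting $B_\rho$ are weak, then $(u_k)$ is bounded in $B_{\rho/2}$. If exactly one cell $O$ meets $B_\rho$, then the functions $u_k/a_k(O)$ are $c'$-nondegenerate in $B_{\rho/2}$, with $c'$ independent of $k$, and converge locally uniformly there to $u_O\mathbf{1}_O$.
\item[(c)] Suppose that $x_k\in\Omega_k$, $x_k\to0$, $G_k(x_k)\to m<\infty$, and that $\liminf_k\inf_{\Omega_k\cap B_1}G_k\ge m$. Then there is a unit vector $e$ such that $\{e\cdot x>0\}$ is a weak cell, in which $u_k\to m^{3/2}(e\cdot x)^3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For each $\rho>0$ and large $k$, Lemma~\ref{LE} and \eqref{ud} give a point of $B_\rho$ where $d_k\ge\rho/C$. Hence $0\in\partial K_\infty$.

If a cell $O$ lies in a strip, then $\sigma:=\sup_Ou_O/v_O$ is finite and positive by \eqref{uO}. Averaging $u_O\le\sigma v_O$ over circles centered at $x\in O$ gives
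\[
u_O(x)+d_\infty(x)^2v_O(x)/4\le\sigma v_O(x)\,.
\]
By \eqref{uO} this implies $(1+1/C)u_O\le\sigma v_O$ in $O$, which contradicts the definition of $\sigma$.

(b) For $x\in\Omega_k\cap B_{\rho/2}$ we apply Lemma~\ref{LE} with $r=\rho/4$. For large $k$, the point $x'$ lies in the fixed compact set $\bar B_{3\rho/4}\cap\{d_\infty\ge\rho/C\}$, which is covered by finitely many cells. The choice $W=1/\psi_k$ gives $u_k(x)\le8u_k(x')$, and both upper bounds follow. If there is only one cell $O$, then $G_k\ge v_k/(21\psi_k)\ge a_k(O)^{2/3}/C$ on the compact set. The choice $W=G_k+\delta/\psi_k$ with $\delta\to0$ transfers this bound to $x$. Any locally uniform limit of $u_k/a_k(O)$ equals $u_O$ in $O$ and vanishes on $K_\infty$.

(c) Fix $\rho\in(0,1/2)$ and apply Lemma~\ref{LE} in $B_\rho(x_k)$ with
\[
W=G_k-\inf_{\Omega_k\cap B_1}G_k+\frac{\psi_k(x_k)}{k\psi_k}\,.
\]
Since $W(x_k)\to0$, we obtain $x_k'\in\bar B_\rho(x_k)$ with $G_k(x_k')\to m$ and $s_k(x_k')\ge(\rho/100)^2$. By \eqref{ud} and \eqref{cmp}, the numbers $d_k(x_k')$, $\psi_k(x_k')$, and $v_k(x_k')$ are bounded above and away from zero. So an accumulation point $x'\in\bar B_\rho$ lies in a weak cell $O$, and the limit $u_0$ of $u_k$ in $O$ is positive at $x'$.

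The function $G_0$ associated with $u_0$ has a local minimum $m$ at $x'$. By \eqref{LG} and the strong minimum principle, $\psi_0$ coincides near $x'$ with an affine function $\ell$ satisfying $|\nabla\ell|^2=m$. By analyticity, $u_0=\ell^3$ in $O$. Now \eqref{uO} gives $0<\ell\le Cd_\infty$ in $O$, whence $O=\{\ell>0\}$. At most two cells are half-planes. Letting $\rho\to0$, we see that one of the cells just found has $0$ on its boundary.
\end{proof}

Weak cells will be handled by Lemma~\ref{Lcell}~(c) and the next lemma.

\begin{lemma}\label{Lhalf}
Let $u\not\equiv0$ be a $c$-nondegenerate solution in $\R^2$ with $f\equiv0$ that vanishes in $\{x_2\ge0\}$. Then $u=A(-x_2-b)_+^3$ for some $A>0$ and $b\ge0$.
\end{lemma}

\begin{proof}
Let $m:=\inf_\Omega G\ge c$. Choose $y_k\in\Omega$ with $G(y_k)\to m$, and $R_k\to\infty$ with $y_k/R_k\to0$. Then $u_k:=u(R_k\cdot)/R_k^3$ is a rescaling sequence. The cell given by Lemma~\ref{Lcell}~(c) must be $\{x_2<0\}$, and there is no other cell. By Lemma~\ref{Lcell}~(b), $u_k\to m^{3/2}(-x_2)_+^3$ locally uniformly.

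Fix $x_0\in\Gamma$ and apply Proposition~\ref{PF} to $m^{-3/2}u_k$, after a rotation, at $x_0/R_k$. We get a bounded sequence $(p_k)$ such that, for each $r>0$ and large $k$,
\[
\big\|u-\big(p_k\cdot(x-x_0)\big)_+^3\big\|_{L_2(B_r(x_0))}\le Cr^{4+\alpha}R_k^{-\alpha}\,.
\]
Letting $k\to\infty$ gives the claim.
\end{proof}

Strong cells require a different tool. It is a four-phase monotonicity argument, in which the error terms have to be prevented from closing a nodal domain.

\begin{lemma}\label{L4}
Let $(\gamma,q)=(1,5)$ or $(\gamma,q)=(7/4,3)$, and let $C_0>0$ and $\rho_0\in(0,1/2)$. There is $A_*$ with the following property. Let $0<\rho_1\le\rho_0/4$, and let $F\in C(B_{2\rho_0})\cap H^1_{loc}(B_{2\rho_0})$ satisfy, for all $\rho\in[\rho_1,2\rho_0]$,
\begin{equation}\label{F}
|F|\le C_0\rho^\gamma\ \text{ in }B_\rho\,,\qquad\pm\Delta F\ge-C_0\rho^{q-2}\ \text{ in }B_\rho\cap\{\pm F>0\}\,.
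\end{equation}
Let $z_1,\dots,z_4\in\partial B_{\rho_1/2}$ be in cyclic order, and let $\eta>0$ be such that
\[
(-1)^iF>-\eta\ \text{ on the segment }[0,z_i]\,,\qquad(-1)^iF(z_i)\ge2\eta\,,\qquad1\le i\le4\,.
\]
Then $\eta\le A_*\rho_1^2$.
\end{lemma}

\begin{proof}
Write $\eta=A\rho_1^2$ and assume that $A$ is large. Constants depend only on $C_0$. For $\rho\ge\rho_1$, let $N_i(\rho)$ be the component of $B_\rho\cap\{(-1)^iF>\eta\}$ containing $z_i$, and put
\[
S_i(\rho):=\sup_{N_i(\rho)}\big((-1)^iF-\eta\big)\ge\eta\,.
\]
We say that $\rho$ is \emph{separating} if $S_i(\rho)>C_0\rho^q$ for all $i$. Every $\rho\in[\rho_1,4\rho_1]$ is separating.

\emph{Step 1: if $\rho$ is separating, then the sets $N_i(\rho)$ are distinct and reach $\partial B_\rho$.}
If $N_i(\rho)\Subset B_\rho$, then \eqref{F} and the maximum principle give $S_i(\rho)\le C_0\rho^q$, which is excluded. Suppose that $N_1(\rho)=N_3(\rho)$. A path in this set from $z_1$ to $z_3$, together with $[z_3,0]\cup[0,z_1]$, forms a closed curve in $B_\rho$ on which $F<\eta$. The broken line $[z_2,0]\cup[0,z_4]$ meets this curve only at $0$, and crosses it there. So the curve winds around $z_2$ or around $z_4$. Since $N_2(\rho)$ and $N_4(\rho)$ avoid the curve, one of them is relatively compact in $B_\rho$, a contradiction. The case $N_2(\rho)=N_4(\rho)$ is symmetric.

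\emph{Step 2: differential inequalities.}
Fix a separating $\rho_*\in[2\rho_1,\rho_0]$. For $\rho_1\le\rho\le\rho_*$ set
\[
h_i:=\big((-1)^iF-\eta\big)\mathbf{1}_{N_i(\rho_*)}\,,\qquad e_i(\rho):=\|\nabla h_i\|_{L_2(B_\rho)}\,.
\]
Then $\Delta h_i\ge-C_0\rho^{q-2}$ in $B_\rho$. Caccioppoli's inequality for $F_\pm$ gives $e_i(\rho)\le C\rho^\gamma$.

By Step~1, each $N_i(\rho_*)$ meets every circle $\partial B_\rho$ with $\rho_1/2\le\rho<\rho_*$. The angular measures $\theta_i(\rho)$ of these intersections are positive, and their sum is at most $2\pi$. In particular $h_i$ vanishes somewhere on each such circle, so that $\|h_i\|_{L_2(B_\rho)}\le C\rho\,e_i(\rho)$ for $\rho\ge\rho_1$. The mean value inequality at $z_i$ gives $\eta\le C(e_i(\rho_1)+\rho_1^q)$, and hence
\[
e_i(\rho_1)\ge A\rho_1^2/C\,.
\]
For almost every $\rho$, integration by parts and Wirtinger's inequality give
\[
e_i^2\le\int_{\partial B_\rho}h_i\,\partial_\rho h_i\,\rd\cH^1+C_0\rho^{q-2}\int_{B_\rho}h_i\,\rd x\le\frac{\rho\theta_i}\pi e_ie_i'+C_1\rho^qe_i\,.
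\]
Introduce
\[
\Phi:=\rho^{-8}\prod_je_j\,,\qquad\Psi_i:=\rho^{q-8}\prod_{j\ne i}e_j\,,\qquad\varepsilon:=\max_i\frac{C_1\rho^q}{e_i}=\frac{C_1\max_i\Psi_i}\Phi\,.
\]
Then $\rho(\log e_i)'\ge(1-\varepsilon)\pi/\theta_i$. Moreover, $\sum_j\pi/\theta_j\ge8$ and $\sum_{j\ne i}\pi/\theta_j\ge9/2$. We also know that $\Phi(\rho_1)\ge A^4/C$ and $\Psi_i\le C\rho^{q-8+3\gamma}\le C$.

\emph{Step 3: $\Phi$ stays large.}
Let $\bar\rho\le\rho_*$ be maximal such that $\Phi\ge\Phi(\rho_1)/2$ on $[\rho_1,\bar\rho]$. On this interval $\varepsilon\le CA^{-4}\le1/9$. We claim that $\Psi_i(\rho)\le C(\rho/\bar\rho)^{1/4}$ there. If $q=3$, this follows from $\Psi_i\le C\rho^{1/4}$. If $q=5$, it follows from $\Psi_i(\bar\rho)\le C$ and
\[
\rho(\log\Psi_i)'\ge\tfrac89\cdot\tfrac92-3=1\,.
\]
Consequently,
\[
\rho(\log\Phi)'\ge-8\varepsilon\ge-CA^{-4}(\rho/\bar\rho)^{1/4}\,.
\]
Integrating, we get $\Phi(\bar\rho)\ge3\Phi(\rho_1)/4$ for large $A$, so that $\bar\rho=\rho_*$. It follows that
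\begin{equation}\label{ei}
e_i(\rho)=\rho^q\Phi/\Psi_i\ge A^4\rho^q/C\,,\qquad\rho_1\le\rho\le\rho_*\,.
\end{equation}

\emph{Step 4: conclusion.}
By Caccioppoli's inequality, $e_i(\rho_*/2)\le C(S_i(\rho_*)+\rho_*^q)$. Together with \eqref{ei} and the monotonicity of $S_i$, this shows that $2\rho_*$ is separating when $A$ is large. By induction there is a separating $\rho_*\in(\rho_0/2,\rho_0]$. For this radius, \eqref{ei} and $e_i\le C$ bound $A$ in terms of $C_0$ and $\rho_0$.
\end{proof}

We also need the classification of null quadrature domains.

\begin{theorem}{\bf\cite{Sa81}}\label{TS}
Let $O\ne\mathbb{C}$ be a domain such that $\int_O\phi\,\rd x=0$ for every integrable holomorphic function $\phi$ on $O$. Then $O$ is a half-plane, the exterior of an ellipse, the exterior of a parabola, or the complement of a proper closed subset of a line.
\end{theorem}

Now let $u$ be $c$-nondegenerate near $\bar B_{r_0}$, with $r_0<1$ and $0\in\Gamma$. Given $r_k\to0$, the functions $u_k:=u(r_k\cdot)/r_k^3$ form a rescaling sequence. We put $M(\rho):=\sup_{B_\rho}u$ and work in one of two settings:
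\begin{itemize}
\item[(I)] $f\in C^{1,1}(\bar B_{r_0})$, and $L_k:=1$;
\item[(II)] $f$ is only bounded, and $L_k:=1+\sup_{r_k\le\rho\le r_0}\rho^{-11/4}M(\rho)$.
\end{itemize}
In setting (I), let $P$ be the first-order Taylor polynomial of $f$ at $0$. By admissibility, $f(0)>0$ or $f\equiv0$, so we may take $r_0$ so small that $P\ge0$ in $B_{2r_0}$. In setting (II), let $P:=0$.

\begin{proposition}\label{PS}
If $a_k(O)/L_k\to\infty$, then the cell $O$ is one of the domains listed in Theorem~\ref{TS}.
\end{proposition}

\begin{proof}
Write $a_k=a_k(O)$.

\emph{Step 1.} Let $t\ge0$ and let $\ell$ be affine with $|\nabla\ell|=1$. The function
\[
h:=\ell\,(v_O+t)-2\nabla\ell\cdot\nabla u_O
\]
is harmonic in $O$. We claim that $h\equiv0$ if $h$ and $\nabla h$ vanish at some point $x_1\in O$.

Suppose not. The leading term of $h$ at $x_1$ is then a harmonic polynomial of degree at least two. So there are $\delta>0$, with $\bar B_\delta(x_1)\subset O$, and points $y_1,\dots,y_4\in\partial B_\delta(x_1)$ in cyclic order, such that $(-1)^ih>0$ on $(x_1,y_i]$. Let $\eta_0:=\min_i|h(y_i)|/3$.

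We return to the original variables. Let $\ell_k(x):=r_k\ell(x/r_k)$, let $\pi_k$ be the orthogonal projection onto $\{\ell_k=0\}$, and set
\[
F_k:=\ell_k\,(v+ta_kr_k)-2\nabla\ell\cdot\nabla u+\frac{\ell_k^3}{12}\big(P+P\circ\pi_k\big)\,.
\]
The Laplacian of the last term is $\ell_kP$. Hence
\[
\Delta F_k=\ell_k\mu+\ell_k(P-f)\,.
\]
On $K$ we have $\nabla u=0$ and $v\ge0$, so $F_k$ is a non-negative multiple of $\ell_k$ there. Thus $\pm\ell_k\mu\ge0$ in $\{\pm F_k>0\}$.

Let $\rho_1:=2\delta r_k$ and $\rho_0:=r_0/10$, and consider balls $B_\rho(r_kx_1)$ with $\rho_1\le\rho\le2\rho_0$. On such a ball $|\ell_k|+|x|\le C\rho$, with $C$ independent of $k$. Note also that $a_kr_k=v(r_kx_O)$.
\begin{itemize}
\item In setting (I), $v$ is bounded and $|\nabla u|\le C|x|$ by \eqref{cmp}. Hence $|F_k|\le C\rho$ and $|\ell_k(P-f)|\le C\rho^3$.
\item In setting (II), \eqref{int} and \eqref{cmp} give $v+a_kr_k\le CL_k\rho^{3/4}$ and $|\nabla u|\le CL_k\rho^{7/4}$. Hence $|F_k|\le CL_k\rho^{7/4}$ and $|\ell_kf|\le C\rho$.
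\end{itemize}
In both settings the continuous function $F:=F_k(r_kx_1+\cdot)/L_k$ satisfies \eqref{F}, with $C_0$ independent of $k$.

Moreover, $F_k(r_k\cdot)/(a_kr_k^2)\to h$ uniformly on $\bar B_\delta(x_1)$. So for large $k$, Lemma~\ref{L4} applies with $z_i=r_k(y_i-x_1)$ and $\eta=\eta_0a_kr_k^2/L_k$. It shows that $a_k/L_k$ is bounded. This contradiction proves the claim.

\emph{Step 2.} For $t\ge0$ define $X_t:O\to\R^2$ by
\[
X_t(x):=x-\frac{2\nabla u_O(x)}{v_O(x)+t}\,,
\]
so that $h=(v_O+t)\,\ell\circ X_t$. Suppose that $\det DX_t(x_1)=0$ for some $t\ge0$ and $x_1\in O$. Choose a unit vector $e$ orthogonal to the range of $DX_t(x_1)$, and take $\ell(x)=e\cdot(x-X_t(x_1))$. By Step~1, $\ell\circ X_t\equiv0$. Since $|X_t(x)-x|\le Cd_\infty(x)$ by \eqref{uO}, it follows that $\partial O\subset\{\ell=0\}$. Then $O$ is a half-plane or the complement of a proper closed subset of a line, and we are done.

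Otherwise $\det DX_t$ never vanishes. It tends to $1$ as $t\to\infty$, so $\det DX_0>0$ in $O$.

\emph{Step 3.} We use the complex variable $z$ and drop the subscript $O$. Then $X_0=z-4u_{\bar z}/v$ and $v=4u_{z\bar z}$, so that
\[
\partial_zX_0=\frac{4u_{\bar z}v_z}{v^2}\,,\qquad\partial_{\bar z}X_0=-\frac{4u_{\bar z\bar z}}v+\frac{4u_{\bar z}v_{\bar z}}{v^2}\,.
\]
The inequality $|\partial_{\bar z}X_0|<|\partial_zX_0|$ shows that $v_z\ne0$ and $v|u_{zz}|\le2|u_z||v_z|$. Hence $\Theta:=4u_{zz}/v_z$ is smooth in $O$, and by \eqref{uO}
\[
|\Theta|\le4|\nabla u|/v\le Cd_\infty\le C|z|\,.
\]
Since $v_z$ is holomorphic and $4u_{zz\bar z}=v_z$, we have $\partial_{\bar z}\Theta=1$.

Let $\phi$ be holomorphic and integrable in $O$. Let $\chi$ be a Lipschitz function on $\R$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_j:=\chi(jd_\infty)\big(1-\chi(|z|/j)\big)$. Then $|\Theta\nabla\chi_j|\le C$, and
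\[
\Big|\int_O\phi\chi_j\,\rd x\Big|=\Big|\int_O\phi\,\Theta\,\partial_{\bar z}\chi_j\,\rd x\Big|\le C\int_{O\cap(\{d_\infty\le2/j\}\cup\{|z|\ge j\})}|\phi|\,\rd x\longrightarrow0\,.
\]
So $\int_O\phi\,\rd x=0$, and Theorem~\ref{TS} applies.
\end{proof}

The last step converts smoothness of $K_\infty$ into regularity of $\Gamma$.

\begin{lemma}\label{Lsm}
Suppose that only one cell $O$ meets some ball $B_\rho$, and that $\partial O$ is a smooth curve through $0$ with $O$ on one side only. Then $0$ is a regular point of $\Gamma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lcell}~(b), $u_0:=u_O\mathbf{1}_O$ is a solution in $B_{\rho/2}$, and it is the limit of uniformly nondegenerate rescalings of $u$. In particular $v_O\mathbf{1}_O=\Delta u_0\in H^1_{loc}(B_{\rho/2})$. So the positive harmonic function $v_O$ vanishes on $\partial O$ near $0$. By boundary regularity and Hopf's lemma,
\[
\Delta u_0(x)=6b\,(e\cdot x)_++o(|x|)
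\]
with $b>0$, where $e$ is the inner normal to $O$ at $0$. By \eqref{uO}, the functions $u_0(r\cdot)/r^3$ are locally bounded as $r\to0$. Any limit differs from $b(e\cdot x)_+^3$ by a harmonic function that vanishes in a half-plane, and thus equals it. Corollary~\ref{CF} now applies.
\end{proof}

\section{Proofs of the Main Results}\label{S5}

\begin{proof}[Proof of Theorem~\ref{T1}]
Part (a) follows from Theorem~\ref{T3} and \eqref{nd}. The set of regular points is relatively open by Proposition~\ref{PF}. For the remaining claims we may work in a ball in which $u$ is $c$-nondegenerate.

Let $\Gamma_0:=\{x\in\Gamma:v(x)=0\}$. By \eqref{vK}, $K$ has density zero at every point of $\Gamma\setminus\Gamma_0$. For $x\in\Gamma_0$ set
\[
\Theta^*(x):=\limsup_{r\to0}r^{1-n}\mu(B_r(x))\,.
\]
Since $v(x)=0$ and $f\ge0$, the mean of $v$ over $\partial B_r(x)$ is at most $\int_0^r\mu(B_t(x))\,|\partial B_t|^{-1}\,\rd t$. Since $u$ is subharmonic and $u(x)=0$, we deduce that
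\begin{equation}\label{dens}
\limsup_{r\to0}r^{-3}\sup_{B_r(x)}u\le C\,\Theta^*(x)\,.
\end{equation}
By \eqref{nd}, $\Theta^*$ is therefore bounded below on $\Gamma_0$ by a positive constant. The density theorem for Radon measures \cite[Theorem~2.56]{AFP00} shows that $\cH^{n-1}(\Gamma_0)$ is locally finite and that $\Theta^*<\infty$ at $\cH^{n-1}$-almost every point.

The measure-theoretic boundary of $K$ is contained in $\Gamma_0$, so $K$ has locally finite perimeter by Federer's criterion \cite[4.5.11]{Fe69}. Since $v=0$ a.e.\ on $K$, also $|\Gamma|=0$. This proves (b).

At $\cH^{n-1}$-almost every point, $K$ has density $0$, or density $1$, or its blow-ups converge in measure to a half-space \cite[Section~3.5]{AFP00}. To prove (c), let $0\in\Gamma_0$ be such a point with $\Theta^*(0)<\infty$, at which $K$ does not have density zero. By \eqref{dens}, a sequence $u(r_k\cdot)/r_k^3$ converges to a $c$-nondegenerate solution $u_0$ in $\R^n$ with $f\equiv0$ and $u_0+|x|^2v_0\le C|x|^3$. By \eqref{nd}, $u_0$ does not vanish identically near $0$. This excludes density $1$, so after a rotation $u_0=0$ in $\{x_n<0\}$.

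Green's formula shows that the bounded function
\[
I(r):=\frac1r\int_{\mathbb{S}^{n-1}}\omega_n\,v_0(r\omega)\,\rd\omega\quad\text{satisfies}\quad I'(r)=r^{-n-1}\int_{B_r}x_n\,\rd\mu_0\ge0\,.
\]
So $I$ has a limit as $r\to0$. Therefore any limit $u_{00}$ of $u_0(\rho_j\cdot)/\rho_j^3$, $\rho_j\to0$, is biharmonic in $\{x_n>0\}$. Its Laplacian belongs to $H^1_{loc}$, vanishes in $\{x_n<0\}$, and grows at most linearly. By reflection and Liouville's theorem it equals $6b(x_n)_+$ for some $b\ge0$. Then $u_{00}-b(x_n)_+^3$ is harmonic and vanishes in a half-space, so $u_{00}=b(x_n)_+^3$. Finally $b>0$ by \eqref{nd}, and $0$ is regular by Corollary~\ref{CF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $x_0=0$ be a point of $\Gamma$ that is not regular. By Theorem~\ref{T3} we are in the situation preceding Proposition~\ref{PS}.

\emph{Step 1.} Assume that setting (I) holds, or that $\rho^{-11/4}M(\rho)$ is bounded in setting (II). Then $(L_k)$ is bounded for every sequence $r_k\to0$, and Proposition~\ref{PS} applies to every strong cell. We show that $K_\infty$ is always contained in a line. Since the sequence is arbitrary, it follows that $K\cap B_r$ lies in a strip of width $o(r)$. Let
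\[
m:=\liminf_{\Omega\ni x\to0}G(x)\in[c,\infty]\,.
\]

Suppose first that $m=\infty$. In a weak cell, $G_k$ would be bounded at each point where $u_O>0$, so all cells are strong. Two disjoint domains from the list in Theorem~\ref{TS} are opposite half-planes. Hence, if $K_\infty$ is not contained in a line, it is a closed half-plane, a closed strip, or the closed convex set bounded by an ellipse or a parabola. Since $0\in\partial K_\infty$ by Lemma~\ref{Lcell}~(a), Lemma~\ref{Lsm} would show that $0$ is regular. So $K_\infty$ lies in a line.

Suppose next that $m<\infty$. Choose $y_k\in\Omega$ with $|y_k|\le r_k/k$ and $G(y_k)\to m$, and apply Lemma~\ref{Lcell}~(c) with $x_k=y_k/r_k$. After a rotation, $\{x_2>0\}$ is a weak cell in which $u_k\to m^{3/2}x_2^3$. There are two cases.

If there is a strong cell, it lies in $\{x_2<0\}$. By Proposition~\ref{PS} it equals $\{x_2<-b\}$ for some $b\ge0$. By Lemma~\ref{Lcell}~(a) there is no further cell, so $K_\infty=\{-b\le x_2\le0\}$. Lemma~\ref{Lsm} excludes $b>0$, and $K_\infty$ is a line.

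If all cells are weak, then by Lemma~\ref{Lcell}~(b) a subsequence of $(u_k)$ converges to a $c$-nondegenerate solution $u_0$ in $\R^2$ with $f\equiv0$. We can write
\[
u_0=m^{3/2}(x_2)_+^3+\tilde u\,,\qquad\tilde u=u_0\mathbf{1}_{\{x_2<0\}}\,.
\]
The function $\Delta\tilde u=v_0\mathbf{1}_{\{x_2<0\}}$ is continuous, non-negative, zero in $\{x_2\ge0\}$, and subharmonic in $\{x_2<0\}$. It is therefore subharmonic in $\R^2$, and $\tilde u$ is itself a $c$-nondegenerate solution. By Lemma~\ref{Lhalf}, either $\tilde u\equiv0$ or $\tilde u=A(-x_2-b)_+^3$ with $A>0$ and $b\ge0$. If $\tilde u\equiv0$ or $b>0$, then $0$ is regular by Corollary~\ref{CF}. Hence $b=0$ and $K_\infty\subset\{u_0=0\}=\{x_2=0\}$.

This proves (a), and it proves (b) when $\rho^{-11/4}M(\rho)$ is bounded.

\emph{Step 2.} It remains to prove (b) when $\rho^{-11/4}M(\rho)$ is unbounded. In setting (II), choose $r_k\to0$ with
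\[
r_k^{-11/4}M(r_k)=L_k-1\longrightarrow\infty\,,
\]
and let $A_k:=M(r_k)/r_k^3$. A subsequence of $u_k/A_k$ converges to a solution $u_\infty$ in $\R^2$ that vanishes on $K_\infty$ and satisfies
\[
\sup_{B_1}u_\infty=1\,,\qquad\sup_{B_R}\big(u_\infty+R^2v_\infty\big)\le CR^{11/4}\,,\quad R\ge1\,.
\]
If $u_\infty\not\equiv0$ in a cell $O$, then Lemma~\ref{LH} gives
\[
a_k(O)\ge A_k/C=(L_k-1)r_k^{-1/4}/C\,,
\]
so Proposition~\ref{PS} applies to $O$. There is at least one such cell.

Suppose that there is exactly one and that it is a half-plane. Then $v_\infty$ is positive and harmonic in this half-plane, vanishes on its boundary, and grows sublinearly. This is impossible. In all other cases $K_\infty$ is contained in a strip or in the convex set bounded by an ellipse or a parabola. Hence
\[
\limsup_{k\to\infty}\frac{|K\cap B_{Rr_k}|}{(Rr_k)^2}\le\frac{|K_\infty\cap\bar B_R|}{R^2}\longrightarrow0\quad\text{as }\ R\to\infty\,,
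\]
which proves (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Set $u:=U+H$ and $\tau_*:=\tau+a\|\nabla U\|_{L_2(D)}^2$. The function $u$ is H\"older continuous. Locally, we solve $\Delta\varphi_1=g$ and $\beta\Delta\varphi=\varphi_1-\tau_*u$. Then $\varphi\in C^2$, and $u+\varphi$ solves the biharmonic obstacle problem with obstacle $\varphi$. Hence $\Delta u\in L_{\infty,loc}(D)$ by \cite{CF79}, and $u$ solves \eqref{op} with $f=(g-\tau_*\Delta u)/\beta$. In particular $u\in C^2(D)$.

Near a point of $K$ where $\Delta u>0$, the set $K$ has measure zero. Near a point of $K$ where $\Delta u=0$, the load $f$ is bounded below by a positive constant, and Theorems~\ref{T1} and~\ref{T2}~(b) apply. If $\tau=a=0$, then $f=g/\beta$, and Theorem~\ref{T2}~(a) applies at every point of $\Gamma$ when $g\in C^{1,1}_{loc}(D)$. This is the case for $g=\lambda(u+W)^{-2}$, since $u\in C^2(D)$.
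\end{proof}

\begin{thebibliography}{99}

\bibitem{Al19} G.~Aleksanyan, \emph{Regularity of the free boundary in the biharmonic obstacle problem}, Calc. Var. Partial Differential Equations, 58 (2019); arXiv:1603.06819.

\bibitem{ACF84} H.~W. Alt, L.~A. Caffarelli, and A.~Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc., 282 (1984), pp.~431--461.

\bibitem{AFP00} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{Ca77} L.~A. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math., 139 (1977), pp.~155--184.

\bibitem{CF79} L.~A. Caffarelli and A.~Friedman, \emph{The obstacle problem for the biharmonic operator}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 6 (1979), pp.~151--184.

\bibitem{CTV05} M.~Conti, S.~Terracini, and G.~Verzini, \emph{On a class of optimal partition problems related to the Fu\v{c}\'{\i}k spectrum and to the monotonicity formulae}, Calc. Var. Partial Differential Equations, 22 (2005), pp.~45--72.

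\bibitem{DGG98} R.~Dal~Passo, H.~Garcke, and G.~Gr\"un, \emph{On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions}, SIAM J. Math. Anal., 29 (1998), pp.~321--342.

\bibitem{DH22} D.~Danielli and A.~Haj~Ali, \emph{A survey on obstacle-type problems for fourth order elliptic operators}, arXiv:2211.09311.

\bibitem{Du04} P.~Duren, \emph{Harmonic Mappings in the Plane}, Cambridge University Press, 2004.

\bibitem{Fe69} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fr71} J.~Frehse, \emph{Zum Differenzierbarkeitsproblem bei Variationsungleichungen h\"oherer Ordnung}, Abh. Math. Sem. Univ. Hamburg, 36 (1971), pp.~140--149.

\bibitem{Fr73} J.~Frehse, \emph{On the regularity of the solution of the biharmonic variational inequality}, Manuscripta Math., 9 (1973), pp.~91--103.

\bibitem{La72} N.~S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

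\bibitem{LNW22} Ph.~Lauren\c{c}ot, K.~Nik, and Ch.~Walker, \emph{Energy minimizers for an asymptotic MEMS model with heterogeneous dielectric properties}, Calc. Var. Partial Differential Equations, 61 (2022); arXiv:2003.14000.

\bibitem{LW18} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{Heterogeneous dielectric properties in models for microelectromechanical systems}, SIAM J. Appl. Math., 78 (2018), pp.~504--530.

\bibitem{LW20} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{Shape derivative of the Dirichlet energy for a transmission problem}, Arch. Ration. Mech. Anal., 237 (2020), pp.~447--496.

\bibitem{LW22} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{Stationary states to a free boundary transmission problem for an electrostatically actuated plate}, arXiv:2202.10210.

\bibitem{Sa81} M.~Sakai, \emph{Null quadrature domains}, J. Analyse Math., 40 (1981), pp.~144--154.

\end{thebibliography}

\end{document}
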